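\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thmAlph}{Theorem}
\renewcommand{\thethmAlph}{\Alph{thmAlph}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\cen}{cen}

\title{Groups acting on injective metric spaces with uniformly short free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a uniform Tits alternative for groups acting properly and coboundedly on injective metric spaces: a finite subset either generates a virtually abelian group, or two words of uniformly bounded length in it freely generate a free group. Hence Helly groups, Garside groups, Artin groups of FC-type and hierarchically hyperbolic groups have uniform exponential growth unless they are virtually abelian, and so do their finitely generated subgroups. For actions on finite-dimensional injective spaces, the bound depends only on the dimension and on the orders of point stabilizers.
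\end{abstract}

\maketitle

\section{Introduction}

This article settles the problem of uniform exponential growth for Helly groups. Throughout, a finite subset $S$ of a group is assumed to be symmetric and to contain the identity whenever it is used as a generating set. The \emph{growth rate} of $G=\gen S$ with respect to $S$ is
\[ w(G,S)=\lim_{k\to\infty}|S^k|^{1/k}. \]
Let $w(G)$ be the infimum over all finite generating sets. One says that $G$ has \emph{uniform exponential growth} when $w(G)>1$.

Negative curvature often forces this property. It holds for non-elementary hyperbolic groups \cite{Kou}, for subgroups of mapping class groups that are not virtually abelian \cite{Man}, and under additional hypotheses for hierarchically hyperbolic groups \cite{ANS} and for groups acting on products of hyperbolic spaces \cite{WY}. On the other hand, Sauer and Schesler recently showed that it can fail for finitely presented groups of exponential growth and for acylindrically hyperbolic groups \cite{SS}. Less is known in nonpositive curvature. Kar and Sageev treated free actions on CAT(0) square complexes \cite{KS}, and Gupta, Jankiewicz and Ng removed the freeness assumption \cite{GJN}.

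A metric space is \emph{injective} if it is geodesic and every family of pairwise intersecting closed balls has a common point. We obtain growth in this setting by producing free subgroups.

\begin{defn}[$N$-short free subgroup]
The group $\gen S$ contains an \emph{$N$-short free subgroup} if two elements of $S^N$ freely generate a free group of rank two.
\end{defn}

An action is \emph{proper} if $\{g: d(x,gx)\le R\}$ is finite for all $x$ and $R$. The space itself need not be locally compact.

\begin{thmAlph}\label{thmA}
Let $G$ act properly and coboundedly by isometries on an injective metric space. There is $N$ such that for every finite $S\subset G$, the group $\gen S$ either is virtually abelian or contains an $N$-short free subgroup.
\end{thmAlph}

\begin{cor}\label{cor:main}
Let $G$ be a Helly group, a weak Garside group of finite type, an Artin group of FC-type, or a hierarchically hyperbolic group. There is $N$ such that every subgroup $H=\gen S$ that is not virtually abelian satisfies $w(H)\ge\sqrt[N]{3}$. Moreover, $H$ is uniformly non-amenable: $\max_{s\in S}|sA\setminus A|\ge |A|/2N$ for every finite $A\subset H$.
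\end{cor}

Helly groups include hyperbolic groups, cocompactly cubulated groups, finitely presented graphical $C(4)$--$T(4)$ groups, and type-preserving uniform lattices in buildings of type $\tilde C_n$ \cite{CCGHO}. To our knowledge, uniform exponential growth was open for Helly groups and for Garside groups. The ordinary Tits alternative is known for cubulated groups \cite{SW} and for hierarchically hyperbolic groups \cite{DHS}, but no form of it is used below. The counterpart of Theorem~\ref{thmA} for linear groups is due to Breuillard and Gelander \cite{BG}.

For finite-dimensional spaces we need neither properness nor coboundedness.

\begin{thmAlph}\label{thmB}
For all $n,b\in\N$ there is $N=N(n,b)$ with the following property. Let $G=\gen S$ act by isometries on an injective metric space of topological dimension at most $n$, with point stabilizers of order at most $b$. Then $G$ either is virtually abelian or contains an $N$-short free subgroup.
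\end{thmAlph}

Our constants come from an ultraproduct argument and are not effective. The dependence on $b$ cannot be removed, and the conclusion of Theorem~\ref{thmA} is false for CAT(0) groups (Examples~\ref{ex:tree} and~\ref{ex:LM}). We do not decide whether CAT(0) groups have uniform exponential growth.

\medskip

Two steps of our argument have counterparts in \cite{GJN}. There, pigeonholing and the Helly property turn elliptic generators into a short hyperbolic isometry. That isometry is then conjugated by the generators, and a dimension count stops the resulting chain of invariant flats. The first step has the following analogue.

\begin{prop}\label{prop:intro}
For all $n,k\in\N$ there is $M$ such that the following holds. If $S$ is a set of at most $k$ isometries of an injective space of dimension at most $n$, then either $S^M$ contains an element of positive translation length, or $\gen S$ fixes a point.
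\end{prop}

Inequalities of this kind go back to Bochi \cite{Boc} for matrices and to Breuillard and Fujiwara \cite{BF} in nonpositive curvature. For related fixed point theorems see \cite{HO,Sch}.

In the second step we cannot expect invariant flats, because the generators may almost preserve a flat over a very long distance. We use instead $\ell^\infty$-cubes that are much larger than the displacement of the generators on them. If there is no short free subgroup, then passing to commutators and conjugates raises the dimension of such a cube. This can happen only boundedly often.

Several other ideas are borrowed. The condition on permutations in Section~\ref{sec:back}, and its relation to cubes, are due to Dress \cite{Dre} and, in coarse form, to J{\o}rgensen and Lang \cite{JL}. Section~\ref{sec:ladder} is modelled on minimal rank arguments for matrix products \cite{GM} and on the avalanche principle \cite{GSc}. Lemma~\ref{lem:cover} is a version of Neumann's covering lemma \cite{Neu}, proved by an argument of Furstenberg \cite{Fur}. Lemma~\ref{lem:typeb} is related to the flipping lemma of Caprace and Sageev \cite{CS}. The use of translation lengths in Section~\ref{sec:proof} follows Gersten and Short \cite{GSh}.

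\subsection*{Organization}
Section~\ref{sec:back} contains background on injective spaces. Section~\ref{sec:ladder} proves a local-to-global principle, and deduces Proposition~\ref{prop:intro} and a criterion for freeness. Section~\ref{sec:pairs} describes what happens when the criterion cannot be met. Section~\ref{sec:cubes} studies almost invariant cubes. The main argument is completed in Section~\ref{sec:proof}, and Section~\ref{sec:app} gives the applications.

\section{Background}\label{sec:back}

\subsection{Injective spaces and centers}
Let $X$ be injective; see \cite{Lan} for the basic theory. Then $X$ is complete, and any balls $B(x_i,r_i)$ with $d(x_i,x_j)\le r_i+r_j$ for all $i,j$ have a common point. Write $d_x=d(x,\cdot)$. Isometries act on functions by $(gu)(y)=u(g^{-1}y)$, and distances between functions are measured in the supremum norm.

\begin{thm}[{\cite{Dre}, \cite[Section~3]{Lan}}]\label{thm:retract}
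There is a $1$-Lipschitz, $\operatorname{Isom}(X)$-equivariant map
\[ \pi\colon\{f\colon X\to\R \mid f(x)+f(y)\ge d(x,y)\text{ for all }x,y\}\longrightarrow X \]
such that $d_{\pi(f)}\le f$. In particular $\pi(d_x)=x$.
\end{thm}

For a finite set $S$ of isometries put $\lambda(S,x)=\max_{s\in S}d(x,sx)$ and $\lambda(S)=\inf_x\lambda(S,x)$. The \emph{translation length} of $g$ is $\tau(g)=\lim d(x,g^kx)/k$.

\begin{lem}\label{lem:average}
Suppose $d(x,wx)\le N\lambda'$ for all $w\in S^N$. Then there is $x'$ with $\lambda(S,x')\le\lambda'$ and $d(x,x')\le N\max\{\lambda(S,x)-\lambda',0\}$.
\end{lem}
\begin{proof}
Let $f=\max\{d_{wx}-j\lambda' : 0\le j<N,\ w\in S^j\}$. Then $f\ge d_x$, and $f-d_x$ is at most the stated bound. For $s\in S$ we have $sf\le f+\lambda'$, using the hypothesis for the terms with $j=N-1$. As $S$ is symmetric, $\|sf-f\|\le\lambda'$. Take $x'=\pi(f)$.
\end{proof}

Let $\cL$ be the set of real-valued functions of the form $u=\sup_x(d_x-r(x))$, where $r\colon X\to\R\cup\{+\infty\}$. These functions are $1$-Lipschitz, and $\cL$ is closed under finite maxima and adding constants. If $u$ and $v$ are given by $r$ and $r'$, put
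\[ (u|v)=\sup_{x,y}\big(d(x,y)-r(x)-r'(y)\big)=\sup(u-r')=\sup(v-r). \]
This depends only on $u$ and $v$. The pairing is symmetric and invariant, and in each variable it commutes with maxima and with adding constants. Also $(u|d_z)=u(z)$ and $(u|v)\le u(z)+v(z)$ for all $z$.

\begin{lem}\label{lem:center}
There is an equivariant $1$-Lipschitz map $\cen\colon\{u\in\cL:(u|u)\le0\}\to X$ with $u(\cen u)\le0$.
\end{lem}
\begin{proof}
The set $A=\{u\le0\}$ is the intersection of the balls $B(x,r(x))$, so it is bounded and nonempty. Adding the ball $B(y,\max\{u(y),0\})$ to the family shows that $d(y,A)\le\max\{u(y),0\}$. Thus $A$ is a $1$-Lipschitz function of $u$ in the Hausdorff metric. Put $\cen u=\pi(\sup_{a\in A}d_a)$. This point lies in every ball containing $A$, hence in $A$.
\end{proof}

\subsection{Frames and cubes}
The \emph{margin} of a square matrix $(A_{ij})$ with respect to a permutation $\iota$ is
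\[ \min_{\sigma\ne\iota}\Big(\sum_iA_{i,\iota(i)}-\sum_iA_{i,\sigma(i)}\Big). \]
It does not change when a constant is added to a row or a column.

An \emph{$m$-frame} is a family $(u_a)$ in $\cL$ indexed by $a\in\{\pm1,\dots,\pm m\}$. Its margin is that of the matrix $(u_a|u_b)$ with respect to $a\mapsto-a$. The margin of $m$ pairs of points in a pseudometric space is defined in the same way from the distance matrix. To compute it, we may give the points any weights $\phi$ and compare the sums of the \emph{slacks} $\phi(p)+\phi(q)-d(p,q)$.

\begin{lem}\label{lem:cube}
An $m$-frame with margin $K>0$ yields an isometric copy in $X$ of the $\ell^\infty$-cube $[-K/4m,K/4m]^m$. An isometry that moves each member of the frame by at most $\lambda$ moves each point of the cube by at most $\lambda$.
\end{lem}
\begin{proof}
Give the arrow $a\to b$, for $a\ne b$, the weight $(u_a|u_{-b})-(u_b|u_{-b})+K/2m$. Every cycle has nonpositive weight. Let $\alpha_a$ be the largest weight of a path starting at $a$, and put $\alpha'_{-b}=(u_b|u_{-b})-\alpha_b$. Then $(u_a|u_{-a})=\alpha_a+\alpha'_{-a}$, and $(u_a|u_b)\le\alpha_a+\alpha'_b-K/2m$ for $b\ne-a$. Subtract $(\alpha_a+\alpha'_a)/2$ from $u_a$. By symmetry of the pairing, we now have $(u_a|u_{-a})=0$, and all other entries are at most $-K/2m$.

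For $t$ in the cube, let $U_t=\max_{1\le i\le m}\max\{u_i-t_i,\,u_{-i}+t_i\}$. Then $(U_t|U_t)\le0$, and $z(t)=\cen U_t$ is $1$-Lipschitz in $t$. Since $u_i+u_{-i}\ge0$, we have $u_i(z(t))=t_i$. Hence $z$ is isometric. The last claim follows from Lemma~\ref{lem:center}.
\end{proof}

\begin{defn}
Let $n\ge1$ and $\delta\ge0$. An injective space $X$ is \emph{$(n,\delta)$-thin} if it contains no isometric copy of an $(n+1)$-dimensional $\ell^\infty$-cube of side greater than $\delta$. Given $\nu\colon\N\to\N$, an action on such a space is \emph{$\nu$-proper} if, for all $x$ and $R$, at most $\nu(R)$ elements move $x$ by at most $R\delta$.
\end{defn}

By Lemma~\ref{lem:cube}, every $(n+1)$-frame in an $(n,\delta)$-thin space has margin at most $(2n+2)\delta$.

\subsection{Ultraproducts}
Fix a non-principal ultrafilter on $\N$; ``almost all'' refers to it. We write $Y^*$ for the ultraproduct of sets $Y_i$, or for the ultrapower of a set $Y$, and apply constructions coordinatewise. An element of $\R^*$ is \emph{finite} if its absolute value is bounded by a real number. It then has a standard part $\st(\cdot)\in\R$. In $\R^*$, we write $a=O(b)$ if $|a|\le Cb$ for some real $C$, and $a=o(b)$ if $b>0$ and $|a|\le\epsilon b$ for every real $\epsilon>0$.

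\section{Short hyperbolic isometries and free pairs}\label{sec:ladder}

In this section we show that, under a bound on margins, cancellation in long products can be controlled by looking at adjacent factors.

A \emph{length function} on a group $H$ is a function $\ell\colon H\to\R$ with $\ell(1)=0$ and $\ell(gh)\le\ell(g)+\ell(h)$. It may be asymmetric and may take negative values. Put $P(g)=\ell(g)+\ell(g^{-1})\ge0$. The \emph{defect} of a product $g_1\cdots g_k$ is $\sum\ell(g_i)-\ell(g_1\cdots g_k)$.

\begin{defn}
Let $\beta\ge0$. A length function is \emph{$(n,\beta)$-tame} if one of the following holds.
\begin{itemize}
\item[(a)] Every matrix $(\ell(g_ih_j))_{0\le i,j\le n}$ has margin at most $\beta$ with respect to the identity.
\item[(b)] $\ell(g)=\ell(g^{-1})$ for all $g$, and any $n+1$ pairs in $H$ have margin at most $\beta$ for the pseudometric $\ell(g^{-1}h)$.
\end{itemize}
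\end{defn}

For an action on an $(n,\delta)$-thin space, $g\mapsto d(x,gx)$ is tame of type (b) with $\beta=(2n+2)\delta$.

A \emph{weighted element} is a pair $V=(g,c)$ with $c\ge\ell(g)$. Products are given by $(g,c)(g',c')=(gg',c+c')$. For $b\in H$ put $e(V,b)=c+\ell(b)-\ell(gb)\ge0$. If $V'=(g',c')$, then
\begin{equation}\label{eq:cocycle}
e(VV',b)=e(V,g'b)+e(V',b).
\end{equation}
Fix $K>0$. A \emph{ladder} of height $k$ for $V$ consists of weighted elements $A_1,\dots,A_k$ and elements $b_1,\dots,b_k$ such that $E(s,t)=e(A_sV,b_t)$ satisfies
\[ E(t,t)<K,\qquad E(s,t)\ge E(t,t)+K\quad\text{for }s<t. \]
Let $R(V)$ be the supremum of the heights of ladders for $V$.

\begin{lem}\label{lem:local}
We have $R(VV')\le\min\{R(V),R(V')\}$. Moreover, let $V_i=(g_i,c_i)$, $1\le i\le k$, satisfy $e(V_k,1)<K$ and $R(V_iV_{i+1})=R(V_{i+1})<\infty$ for $i<k$. Then
\[ \ell(g_1\cdots g_k)\ge\sum_i(c_i-K). \]
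\end{lem}
\begin{proof}
Let $(A_s,b_t)$ be a ladder for $VV'$. Then $(A_sV,b_t)$ is a ladder for $V'$. By \eqref{eq:cocycle}, $(A_s,g'b_t)$ is a ladder for $V$.

Suppose that $e(V',b)<K$ and $e(V,g'b)\ge K$ for some $b$. Then $e(A_sVV',b)\ge e(VV',b)\ge e(V',b)+K$. So the ladder for $V'$ above can be extended by $(1,0)$ and $b$. Hence, if $R(VV')=R(V')<\infty$, then $e(V',b)<K$ implies $e(V,g'b)<K$. By descending induction, $e(V_i,g_{i+1}\cdots g_k)<K$ for all $i$. Now sum over $i$.
\end{proof}

\begin{lem}\label{lem:height}
There is $r=r(n)\ge1$ such that if $\ell$ is $(n,\beta)$-tame and $K>2\beta$, then $R(g,c)\le r$. In type (b) we assume in addition that $c\ge(2n+3)K$.
\end{lem}
\begin{proof}
Take a ladder. For $t<s$ let $\underline E(s,t)=\min_{s'\le s}E(s',t)\in[0,K)$, and colour $\{t,s\}$ by $\lfloor 2n\underline E(s,t)/K\rfloor$. If the height exceeds a constant $r(n)$, Ramsey's theorem gives a monochromatic set $t_0<s_0<\dots<t_n<s_n$. Choose $\sigma_i\le s_i$ with $E(\sigma_i,t_i)=\underline E(s_i,t_i)$. Then
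\[ E(\sigma_j,t_i)\ge E(\sigma_i,t_i)-K/2n\quad(j>i),\qquad E(\sigma_j,t_i)\ge E(\sigma_i,t_i)+K\quad(j<i). \]
Every nontrivial permutation uses an entry with $j<i$. So, writing $A_s=(a_s,c_s)$, the matrix $\ell(a_{\sigma_j}gb_{t_i})$ has margin at least $K/2>\beta$. This is impossible in type (a).

In type (b), pair $p_i=a_{\sigma_i}^{-1}$ with $q_i=gb_{t_i}$, and give these points the weights $c_{\sigma_i}+c/2$ and $\ell(b_{t_i})+c/2$. The slack of $(p_j,q_i)$ is $E(\sigma_j,t_i)$, so the pairing has total slack less than $(2n+2)K$. The slack of $(p_i,p_j)$ or $(q_i,q_j)$ is at least $c\ge(2n+3)K$. The permutations exchanging the $p$'s with the $q$'s were treated above. Hence the margin is at least $K/2$, again a contradiction.
\end{proof}

Put $C_0=4(n+1)(2n+3)$.

\begin{prop}\label{prop:short}
There are $M$ and $\theta<1$, depending only on $n$ and $k$, such that the following holds. Let $S$ be a set of at most $k$ isometries of an $(n,\delta)$-thin space, and suppose $\lambda=\lambda(S,x)>C_0\delta$. Then either
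\begin{enumerate}
\item there are $1\le j\le M$ and $g\in S^j$ with $\tau(g)\ge j\lambda/2$, or
\item there is $x'$ with $d(x,x')\le\lambda$ and $\lambda(S,x')\le\theta\lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\ell(g)=d(x,gx)$ and $K=\lambda/(2n+3)$. Give each letter of $S$ the weight $\lambda$. By Lemma~\ref{lem:height}, every nonempty word has $R\le r$. Put $l_0=1$, $l_{j+1}=l_j(k^{l_j}+1)$ and $M=l_{r+1}$. If $\ell\le M\lambda-K$ on $S^M$, then Lemma~\ref{lem:average} gives (2) with $\theta=1-1/((2n+3)M)$.

Otherwise some word $W$ of length $M$ has $e(W,1)<K$, and so do its subwords. Cut $W$ into blocks of length $l_j$, and let $R_j$ be the largest value of $R$ on these blocks. The sequence $R_j$ is nonincreasing, so $R_j=R_{j+1}$ for some $j\le r$. Take a block of length $l_{j+1}$ attaining $R_{j+1}$, and let $V_1,V_2,\dots$ be its blocks of length $l_j$. By monotonicity, $R(V_i)=R(V_iV_{i+1})=R_j$ for all $i$. Two of these blocks are equal, say $V_p=V_q$ with $p<q$. Lemma~\ref{lem:local} applies to all powers of $g=V_p\cdots V_{q-1}$. It gives $\tau(g)\ge(q-p)(l_j\lambda-K)$, which proves (1).
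\end{proof}

\begin{cor}\label{cor:near}
For every $x$ there is $x'$ with $\lambda(S,x')\le\max\{2\lambda(S),C_0\delta\}$ and $d(x,x')\le\lambda(S,x)/(1-\theta)$.
\end{cor}
\begin{proof}
Alternative (1) implies $\lambda(S)\ge\lambda/2$. So we can apply (2) until the first inequality holds. If this never happens, the points converge to a fixed point.
\end{proof}

The same iteration with $\delta=0$ proves Proposition~\ref{prop:intro}. Next we produce free groups. Call $a,b\in H$ an \emph{undistorted pair} if there is $c>0$ with $P(w(a,b))\ge c|w|$ for every reduced word $w$. Such a pair freely generates a free group.

\begin{prop}\label{prop:free}
There is $M_0=M_0(n)$ such that the following holds. Let $\ell$ be $(n,\beta)$-tame, let $K>2\beta$, and let $\mu$ be a finitely supported symmetric probability measure on $H$. Suppose that
\begin{enumerate}
\item $P\ge(4n+6)K$ on the support of $\mu$, and
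\item a product of $M_0$ independent $\mu$-random elements has defect less than $K$ with probability at least $0.99$.
\end{enumerate}
Then two products of at most $M_0$ elements of the support form an undistorted pair.
\end{prop}
\begin{proof}
Give each letter $g$ in the support the weight $\ell(g)$. By (1) and Lemma~\ref{lem:height}, every nonempty word has $R\le r$. Let $M_0=2^{100r}$. The expectation of $R$ on a random word of length $2^j$ is nonincreasing in $j$. So for some $j<100r$ it drops by at most $0.01$ between $j$ and $j+1$. For independent random words $U,U'$ of length $2^j$, we therefore have $R(UU')=R(U')$ with probability at least $0.99$. By (2), $e(U,1)<K$ with probability at least $0.99$.

Take four independent such words $U_1,\dots,U_4$. Their formal inverses have the same law. With probability at least $1-0.48-0.08$, all $48$ pairs $(U_i^{\pm1},U_{i'}^{\pm1})$ with $i\ne i'$ satisfy the first condition, and all $8$ words $U_i^{\pm1}$ satisfy the second. Put $a=U_1U_2$ and $b=U_3U_4$.

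A reduced word $w$ in $a,b$ is a concatenation of $2|w|$ words $U_i^{\pm1}$ with distinct adjacent indices. Apply Lemma~\ref{lem:local} to $w$ and to $w^{-1}$, and add. By (1), we get $P(w(a,b))\ge2|w|(4n+4)K$.
\end{proof}

\section{Length functions without undistorted pairs}\label{sec:pairs}

In this section $H$ is finitely generated and $\ell$ is a tame length function on $H$. We extend $\ell$ to the ultrapower $H^*$, and call a product in $H^*$ \emph{aligned} if its defect is finite. Consecutive subproducts of an aligned product are aligned.

Call $E\subset H$ \emph{Noetherian} if finite intersections of left translates of $E$ satisfy the descending chain condition. If $E$ is not Noetherian, there are infinite sequences $a_i,b_i$ in $H$ with
\begin{equation}\label{eq:chain}
a_ib_i\notin E,\qquad a_ib_j\in E\quad\text{for }i<j.
\end{equation}

\begin{lem}\label{lem:cover}
If finitely many Noetherian sets cover $H$, then one of them contains a coset of a finite index subgroup.
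\end{lem}
\begin{proof}
Let $S$ generate $H$. By the Markov--Kakutani theorem, there is a finitely additive probability measure $\mathfrak m$ on $H$ with $\mathfrak m(Y)=|S|^{-1}\sum_{s\in S}\mathfrak m(sY)$ for all $Y$. Its null sets are invariant under left translation. One of the given sets $E$ has positive measure. Choose $W\subset E$ minimal among finite intersections of translates of $E$ with positive measure.

All translates of $W$ are minimal too, so distinct translates meet in a null set. Their measures therefore have sum at most $1$ and attain a maximum. By the averaging identity, they all attain it. So $W$ has finitely many translates, and it is a union of cosets of its stabilizer.
\end{proof}

\begin{lem}\label{lem:typea}
Suppose that $\ell$ is of type (a), $P$ is unbounded, and there is no undistorted pair. Then there is a finite index subgroup $H_0$ such that for all finite $B\subset H_0$ and all $k$, there are $g,h\in H$ with
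\[ \ell(g\eta h)<\ell(g)+\ell(h)-k\qquad\text{for all }\eta\in B. \]
\end{lem}
\begin{proof}
For $g,h\in H^*$ let $E(g,h)=\{\gamma\in H: g\gamma h\text{ is not aligned}\}$. This set is Noetherian. Indeed, given \eqref{eq:chain}, the defects of the products $(ga_i)(b_jh)$ are nonnegative, finite for $i=j$, and infinite for $i<j$. This gives an infinite margin, contrary to (a). The same argument with the products $(gb_j^{-1})(a_i^{-1}h)$ shows that $E(g,h)^{-1}$ is Noetherian.

If some $E(g,h)$ contains a coset $H_0\gamma$ of a finite index subgroup, then suitable coordinates of $g$ and $\gamma h$ satisfy the conclusion. Suppose not. By Lemma~\ref{lem:cover}, finitely many sets $E(g,h)^{\pm1}$ never cover $H$.

Take $x\in H^*$ with $P(x)$ infinite. Choose $\gamma_1,\dots,\gamma_k\in H$ in turn, so that $g\gamma_j^{\pm1}h$ is aligned whenever $g,h$ are words of length at most $3M_0$ in $x^{\pm1},\gamma_1^{\pm1},\dots,\gamma_{j-1}^{\pm1}$. Let $\mu$ be the law of $\gamma_ix^{\pm1}\gamma_j^{-1}$, with indices and sign chosen uniformly. A product of $M_0$ such elements with $2M_0$ distinct indices is aligned: split it at the largest index and continue with the two parts.

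For large $k$, the indices are distinct with probability at least $0.99$. Let $K>2\beta$ be a real number exceeding the finitely many finite defects involved. After replacing $x$ by a suitable coordinate, Proposition~\ref{prop:free} gives an undistorted pair, a contradiction.
\end{proof}

\begin{lem}\label{lem:typeb}
Suppose that $\ell$ is of type (b) and there is no undistorted pair. Let $\psi\colon H\to[0,\infty)$ be such that $\psi(gh)\le\psi(g)+\ell(h)$, the function $\psi(g)-\psi(g^{-1})$ is bounded, and $\ell-\psi$ is unbounded above. Then there is a finite index subgroup $H_0$ such that for all finite $B\subset H_0$ and all $k$, there is $h\in H$ with
\[ \ell(h)-\psi(h)>k,\qquad \ell(h^{-1}\eta h)<2\ell(h)-2k\quad\text{for all }\eta\in B. \]
\end{lem}
\begin{proof}
Give each $p\in H^*$ the weight $\ell(p)$, so that the slack of $(p,q)$ is the defect of $p^{-1}q$. We first observe:
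\begin{itemize}
\item[$(\dagger)$] There are no $p_0,\dots,p_n,q_0,\dots,q_n\in H^*$ such that every $p_i^{-1}q_i$ is aligned, no $p_i^{-1}q_j$ with $i<j$ is aligned, and no $q_i^{-1}q_j$ is aligned.
\end{itemize}
Indeed, the pairing $p_i\leftrightarrow q_i$ would be the only permutation with finite total slack, contrary to (b).

Let $\mathcal D$ be the nonempty set of $x\in H^*$ for which $\ell(x)-\psi(x)$ is positive infinite. It is closed under inversion, and it contains $xw$ whenever $x\in\mathcal D$ and $xw$ is aligned. Put $E_x=\{\gamma\in H:x^{-1}\gamma x\text{ is not aligned}\}$. It suffices to find $x\in\mathcal D$ such that $E_x$ contains a finite index subgroup, since we can then take $h$ to be a coordinate of $x$. Suppose there is none.

\emph{Step 1: there is $x\in\mathcal D$ such that $uxw$ is aligned whenever $ux$ and $xw$ are.} Otherwise, starting from any $x_0\in\mathcal D$, choose $u_i,w_i$ violating this property for $x_i$, and put $x_{i+1}=x_iw_i$. For $i<j$, the element $x_j$ is an aligned product beginning with $x_{i+1}$, so $u_ix_j$ is not aligned. For $i\le j$, the defect of $x_i^{-1}x_j$ differs from $2\ell(x_i)$ by a finite amount. So $p_i=u_i^{-1}$ and $q_i=x_i$ contradict $(\dagger)$. Fix $x$ as in this step. By symmetry, $x^{-1}$ has the same property.

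\emph{Step 2: there are arbitrarily large cliques.} Here $E=E_x$, and a \emph{clique} is a set of elements $\gamma_i\in H$ with $\gamma_i^{-1}\gamma_j\notin E$ for $i\ne j$. Note that $1\in E=E^{-1}$. Suppose cliques have bounded size. Then $E$ is Noetherian. Indeed, given \eqref{eq:chain}, Ramsey's theorem lets us assume that $b_i^{-1}b_j\in E$ for all $i,j$. Then $p_i=a_i^{-1}x$ and $q_i=b_ix$ contradict $(\dagger)$.

Among finite intersections of translates of $E$, including $H$ itself, choose a minimal one $W$ that contains a finite index subgroup $H_0$. A maximal clique $\{\gamma_i\}$ in $H_0$ gives $H_0\subset\bigcup\gamma_iE$. By Lemma~\ref{lem:cover} for $H_0$, there is $\gamma\in H_0$ such that $\gamma E$ contains a finite index subgroup of $H_0$. By minimality $W\subset\gamma E$. Hence $H_0\subset E$, a contradiction.

\emph{Step 3: an undistorted pair.} Since $E_{x^{-1}}\ne H$, there is $\eta\in H$ such that $x\eta^{\pm1}x^{-1}$ is aligned. Take a large clique, and let $\mu$ be the law of $\gamma_ix\eta^{\pm1}x^{-1}\gamma_j^{-1}$, with indices and sign chosen uniformly. In a product of $M_0$ such elements with distinct indices, the subproduct spanned by any two successive occurrences of $x^{\pm1}$ is aligned. By Step~1 and induction, the whole product is aligned. As in Lemma~\ref{lem:typea}, Proposition~\ref{prop:free} now gives an undistorted pair, a contradiction.
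\end{proof}

\begin{lem}\label{lem:hom}
If $\ell$ is of type (a) with $\beta=0$ and $P$ is bounded, then $\ell$ is at bounded distance from a homomorphism $H\to\R$.
\end{lem}
\begin{proof}
The function $D(g,h)=\ell(gh)-\ell(g)-\ell(h)$ takes values in $[-\sup P,0]$. Suppose the two iterated limits of $D(g_i,h_j)$ exist and differ. Selecting rows and columns alternately, we find a square submatrix of size $n+1$ whose entries are near the smaller limit on one side of the diagonal, and near the larger limit elsewhere. Its margin is positive, a contradiction.

By Grothendieck's criterion \cite{Gro}, a bounded subset of $\ell^\infty(H)$ is relatively weakly compact if its iterated limits agree whenever both exist. So $\{D(g,\cdot):g\in H\}$ is relatively weakly compact. Left translation acts by affine isometries on $(\ell+\ell^\infty(H))/\R$, and the orbit of $\ell$ therefore has weakly compact closed convex hull. A group of affine isometries of such a set has a fixed point \cite{RN}. If $f$ represents it, then $f(gh)-f(h)$ does not depend on $h$. So $f-f(1)$ is a homomorphism.
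\end{proof}

\section{Groups that almost preserve a cube}\label{sec:cubes}

Fix $n$ and $\nu$. In this section and the next, $G_i=\gen{S_i}$ acts $\nu$-properly on an $(n,\delta_i)$-thin space $X_i$, and \emph{contains no $i$-short free subgroup}. Form the ultraproducts $G^*$, $X^*$, $\cL^*$ and $S^*$, and put $\delta=(\delta_i)$. Let $\Gamma\le G^*$ be the subgroup generated by $S^*$.

For a subgroup $\Delta\le\Gamma$ with finite generating set $T$, define its \emph{scale} by
\[ L(\Delta)=\delta+\lambda(T)\in\R^*. \]
Another choice of $T$ changes it by a bounded factor. Write $L=L(\Delta)$, and assume in this section that $L>0$. If the generators move $y\in X^*$ by $O(L)$, then $\ell_y(\gamma)=\st(d(y,\gamma y)/L)$ is a tame length function of type (b) on $\Delta$.

\begin{lem}\label{lem:transfer}
The length function $\ell_y$ has no undistorted pair.
\end{lem}
\begin{proof}
Suppose $P(w(a,b))\ge c|w|$ for all reduced $w$. Let $E_k$ be the expectation of $\ell_y$ after $k$ steps of the simple random walk on $\gen{a,b}$. It is subadditive in $k$, so $E_k/k$ converges. Hence a product of $M_0$ independent walks of $k$ steps has expected defect $M_0E_k-E_{M_0k}$, which is sublinear in $k$.

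Let $\mu$ be the law of the walk after $k$ steps, conditioned on having reduced length at least $k/4$. This condition holds with probability tending to $1$. Put $K=ck/(16n+32)$. For large $k$ we have $K>4n+4$, and by Markov's inequality both hypotheses of Proposition~\ref{prop:free} hold, with strict inequalities.

Only finitely many lengths are involved. So the hypotheses also hold, for almost all $i$, for the $(n,2n+2)$-tame length function $d(y_i,\cdot\,y_i)/L_i$ on $G_i$. The coordinates of $a$ and $b$ have bounded $S_i$-length. Thus almost all $G_i$ contain an $N$-short free subgroup with $N$ independent of $i$, a contradiction.
\end{proof}

\begin{defn}
The group $\Delta$ is \emph{$m$-thick} if there is an $m$-frame in $\cL^*$ with margin $K$ such that $\delta=o(K)$ and the generators of $\Delta$ move each member by $o(K)$. Every $\Delta$ is $0$-thick.
\end{defn}

Thickness passes to finitely generated subgroups, and $m\le n$ by Lemma~\ref{lem:cube}.

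Suppose $\Delta$ is $m$-thick with $m\ge1$. Take the centers of the facets of the cube from Lemma~\ref{lem:cube}, and now write $K$ for half its side. By Corollary~\ref{cor:near}, we can move these centers by $o(K)$ to points $x_a$ that the generators displace by $O(L)$. Put
\[ f_a=d_{x_a}-\tfrac12d(x_a,x_{-a}),\qquad F=\max_af_a,\qquad z=\cen F. \]
Then $L=o(K)$, the generators move $z$ by $O(L)$, and
\begin{equation}\label{eq:adapted}
(f_a|f_{-a})=0,\qquad (f_a|f_b)\le-K+o(K)\ \ (b\ne-a),\qquad f_a(z)=0,\qquad f_a\le d_z.
\end{equation}
We call this a frame \emph{adapted} to $\Delta$. For $m=0$, an adapted frame is just a point $z$ with displacement $O(L)$.

The next lemma splits one direction of a cube into two.

\begin{lem}\label{lem:split}
Let $u,u'\in\cL^*$ be within $o(K)$ of $f_a$. Let $y,y'$ be points at which $f_a\ge d_z-o(K)$, and suppose
\[ K'=(u-u')(y)-(u-u')(y')>0. \]
Then there is an $(m+1)$-frame with margin at least $K'$. Any element that moves $u$, $u'$, $z$ and all $f_b$ by at most $\lambda$ moves its members by at most $\lambda$.
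\end{lem}
\begin{proof}
Note that $K'=o(K)$. Add a constant of size $o(K)$ to $u'$ so that $(u-u')(y)=(u'-u)(y')=K'/2$. Choose $\epsilon=o(K)$ with $\epsilon\ge0$, $u,u'\le d_z+\epsilon$, $u(y)\ge d_z(y)-\epsilon$ and $u'(y')\ge d_z(y')-\epsilon$. Put
\[ \rho=\max\{u,\ u'+K'/2,\ d_z-\epsilon\},\qquad v=\sup_x\,(d_x-\rho(x))\le d_z+\epsilon. \]
Since $\rho(y)=u(y)$, we have $(u|v)=\sup(u-\rho)=0$. Also $(u'|v)\le-K'/2$. Define $v'$ by exchanging the roles of $u$ and $u'$. Replace the pair $(f_a,f_{-a})$ by the two pairs $(u,v)$ and $(u',v')$. The displacement bound is clear from the formulas.

The pairing of the new frame has sum $0$, and all entries of its matrix are at most $2\epsilon$. So a permutation that uses an entry $\le-K+o(K)$ has sum at most $-K'$. By \eqref{eq:adapted}, every other permutation exchanges $\{u,u'\}$ with $\{v,v'\}$ and sends each remaining $f_b$ to $f_{-b}$. Unless it is the pairing, it uses at least two entries $\le-K'/2$, and its other entries are $0$.
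\end{proof}

For an adapted frame, consider the $\Delta$-invariant sets $Y_a=\{y\in X^*: d_z(y)-f_a(y)=O(L)\}$, which contain $z$. Define length functions on $\Delta$ by
\[ \ell_a(\gamma)=\sup_{y\in Y_a}\st\frac{(\gamma f_a-f_a)(y)}{L}. \]
Since $\ell_a\le\ell_{x_a}$, they have no undistorted pairs.

\begin{lem}\label{lem:tame}
Each $\ell_a$ is tame of type (a), with $\beta=(2n+2)\st(\delta/L)$.
\end{lem}
\begin{proof}
Suppose $(\ell_a(g_ih_j))$ has margin greater than $\beta$. Choose $y_i\in Y_a$ nearly attaining the supremum that defines $\ell_a(g_ih_i)$. Put $p_j=h_jx_a$ and $q_i=g_i^{-1}y_i\in Y_a$. Up to row constants and an arbitrarily small error, the matrix $d(q_i,p_j)/L$ is bounded above by $\ell_a(g_ih_j)$, with equality on the diagonal. So the matrix $d(q_i,p_j)$ has margin greater than $(2n+2)\delta$.

Let $D=d(x_a,z)=K+o(K)$. Give $p_j$ the weight $D/2$ and $q_i$ the weight $d_z(q_i)+D/2$. The slacks of the pairs $(p_j,q_i)$ are $O(L)$. Those of $(p_i,p_j)$ and $(q_i,q_j)$ are at least $K-o(K)$. Hence the $n+1$ pairs $(p_i,q_i)$ have margin greater than $(2n+2)\delta$, contrary to thinness.
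\end{proof}

\begin{prop}\label{prop:structure}
Suppose $\Delta$ is $m$-thick and no finite index subgroup is $(m+1)$-thick. Then for any adapted frame there is a real number $C$ such that, for all $\gamma\in\Delta$ and all $a$,
\[ \ell_a(\gamma)+\ell_a(\gamma^{-1})\le C,\qquad \ell_z(\gamma)\le\max_b\ell_b(\gamma)+C. \]
For $m=0$ the maximum is read as $0$.
\end{prop}
\begin{proof}
We use the following construction twice. Let $\Delta_0\le\Delta$ have finite index, with word length $|\cdot|$. Choose $\lambda\ge L$ with $\lambda=O(L)$, such that the generators of $\Delta_0$ move $z$ and all $f_b$ by at most $\lambda$. For $u\in\cL^*$ within $O(L)$ of $d_z$ or of some $f_b$, put
\[ \hat u=\max_{\eta\in\Delta_0}\,(\eta u-2\lambda|\eta|). \]
Only finitely many terms matter, because $\eta u\le u+\lambda|\eta|+O(L)$ uniformly in $\eta$. So $\hat u$ lies in $\cL^*$, within $O(L)$ of $u$, and the generators of $\Delta_0$ move it by at most $2\lambda$.

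In both cases we will find, for every $k\in\N$, an $(m+1)$-frame with margin at least $kL$ and displacement at most $2\lambda$. A diagonal choice of coordinates then gives one whose margin is an infinite multiple of $L$. This makes $\Delta_0$ $(m+1)$-thick, a contradiction.

\emph{The first inequality.} Suppose it fails for $a$, and write $f=f_a$. Apply Lemma~\ref{lem:typea} to $\ell_a$. It gives $\Delta_0$ and, for each $k$, elements $g,h$ for the ball $B$ of radius $k$. Put $u=hf-\ell_a(h)L$. Then $u\le f+L$ on $Y_a$, and $u(y)\ge f(y)-L$ for some $y\in Y_a$. Choose $y''\in Y_a$ with $(gf-f)(y'')\ge(\ell_a(g)-1)L$, and put $y'=g^{-1}y''$. For $|\eta|\le k$,
\[ \eta u(y')=(g\eta hf)(y'')-\ell_a(h)L\le f(y'')+(\ell_a(g)-k)L\le f(y')-(k-1)L. \]
For $|\eta|>k$ we use $\eta u(y')\le f(y')+L+\lambda|\eta|$. Together these give $\hat u(y')\le f(y')-(k-1)L$, while $\hat u(y)\ge f(y)-L$. Lemma~\ref{lem:split} for $\hat u$ and $f$ gives a frame with margin at least $(k-2)L$, as required.

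\emph{The second inequality.} Put $\psi(\gamma)=\st(F(\gamma z)/L)\ge0$. If $m=0$, put $\psi=0$ and omit $F$ below. Since $z\in Y_a$, the first inequality gives
\begin{equation}\label{eq:coord}
\ell_a(\gamma)-C\le-\ell_a(\gamma^{-1})\le\st\big(f_a(\gamma^{-1}z)/L\big)\le\ell_a(\gamma).
\end{equation}
As $f_a+f_{-a}\ge0$, we get $\ell_a+\ell_{-a}\ge0$. Applying this to $\gamma^{-1}$ shows that $\ell_a+\ell_{-a}\le2C$. Hence both $\psi(\gamma)$ and $\psi(\gamma^{-1})$ are at bounded distance from $\max_b\ell_b(\gamma)$.

So if the second inequality fails for every constant, Lemma~\ref{lem:typeb} applies to $\ell_z$ and $\psi$. It gives $\Delta_0$ and, for each $k$, an element $h$ for the ball $B$ of radius $2k$. Put $u=d_{hz}-d(z,hz)+kL$. For $\eta\in\Delta_0$,
\[ (u|\eta u)=d(hz,\eta hz)-2d(z,hz)+2kL. \]
This is at most $0$ if $|\eta|\le2k$, and at most $\lambda|\eta|+2kL\le2\lambda|\eta|$ otherwise. Also
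\[ (\eta u|F)=F(\eta hz)-d(z,hz)+kL\le\lambda|\eta|. \]
Therefore $U=\max\{\hat u,F\}$ satisfies $(U|U)\le0$. The point $q=\cen U$ has displacement at most $2\lambda$, and $F(q)\le0$ and $u(q)\le0$. Since $u(z)=kL$, the distance $D=d(z,q)$ satisfies $kL\le D\le2d(z,hz)=O(L)$.

Add the pair $(d_z-D/2,\ d_q-D/2)$ to the frame. Paired members have entry $0$, and all other entries are at most $-D/2$. So the margin is at least $kL/2$, as required.
\end{proof}

\section{The uniform Tits alternative}\label{sec:proof}

We keep the setting of Section~\ref{sec:cubes}, and write $H'$ for the commutator subgroup of $H$.

\subsection{Abelian subgroups}
Put $\nu_0=\nu(C_0)$ and $e=\nu_0!$. If $T\subset G_i$ is finite and $\lambda(T)=0$, then Corollary~\ref{cor:near}, applied to each $T^k$, shows that $|\gen T|\le\nu_0$. By Lemma~\ref{lem:average}, this covers finite subgroups, and cyclic subgroups whose generator has $\tau=0$. Consequently, in $G_i$ and in $G^*$,
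\begin{equation}\label{eq:torsion}
\text{locally finite subgroups have order at most $\nu_0$, and $\tau(g)=0$ implies $g^e=1$.}
\end{equation}

\begin{lem}\label{lem:abelian}
If $H\le G^*$ normalizes an abelian subgroup $A\le G^*$, then the centralizer in $H$ of $A^e=\{a^e:a\in A\}$ has index dividing $(2n)!$.
\end{lem}
\begin{proof}
First let $B\le G_i$ be finitely generated and abelian. Then $\tau$ extends to a seminorm on $B\otimes\R$. Suppose its dual unit ball has $n+1$ distinct pairs of exposed points $\pm\phi_j$, exposed by vectors $\pm v_j$. Weight the vectors $\pm v_j$ by $\tau$. Two of them, $v$ and $v'$, have slack zero exactly when $v$ and $-v'$ expose the same point. So these pairs have positive margin. Approximating them by rational vectors and passing to large multiples, we get pairs of orbit points in $X_i$ with arbitrarily large margin, which is impossible. A compact convex set is the closed convex hull of its exposed points, so the dual ball is a polytope. Its vertex set $\Phi(B)$ has at most $2n$ elements, and $\tau=\max\Phi(B)$. If $B\le B_1$, every member of $\Phi(B)$ extends to a member of $\Phi(B_1)$.

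For finite $E\subset A$, we thus get a set $\Phi(E)$ of at most $2n$ homomorphisms from the ultraproduct $A_E$ of the groups $\gen{E_i}$ to $\R^*$. Choose $E_0$ maximizing $|\Phi(E_0)|$. For $E_0\subset E\subset E_1$, restriction is a bijection $\Phi(E_1)\to\Phi(E)$. In the limit we get a set $\Phi$ of at most $2n$ homomorphisms on $\bigcup_EA_E$ with $\tau=\max\Phi$. It does not depend on $E_0$, so $H$ permutes it. If $h$ fixes $\Phi$ pointwise and $a\in A$, then $\tau([h,a])=0$. By \eqref{eq:torsion}, $[h,a^e]=[h,a]^e=1$.
\end{proof}

We use Schur's theorem that a group whose center has finite index has finite commutator subgroup. Conversely, in a finitely generated group with finitely many commutators, the center has finite index.

\begin{lem}\label{lem:extension}
Let $T_i\subset G_i$ be finite sets, not necessarily of bounded size, and let $H=\gen{T^*}$. Suppose every finitely generated subgroup of $H'$ is virtually abelian. Then almost all $\gen{T_i}$ are virtually abelian. If $H$ is finitely generated, it is virtually abelian too.
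\end{lem}
\begin{proof}
Let $V\le H'$ be finitely generated. Apply Lemma~\ref{lem:abelian} to a normal abelian subgroup of finite index in $V$. We get a normal subgroup $V_0$, of index dividing $(2n)!$, whose center has finite index. Then $|V_0'|\le\nu_0$, so conjugacy classes in $V_0$ have size at most $\nu_0$, and $e$-th powers are central in $V_0$. Hence, with $q=(2n)!\,e$, the $q$-th powers in $H'$ generate an abelian normal subgroup $A$ of $H$.

By Lemma~\ref{lem:abelian}, the centralizer $H_1$ of $A^e$ in $H$ has finite index. Let $Q=H'\cap H_1$. Finitely generated subgroups of $Q$ are virtually abelian, and their $qe$-th powers are central. So their centers have finite index. By Schur's theorem and \eqref{eq:torsion}, the torsion elements of $Q$ form a finite subgroup $J$, and $Q/J$ is torsion-free abelian. The group $H_1$ centralizes the $qe$-th powers in $Q$, so it acts trivially on $Q/J$. Thus $H_1/J$ is nilpotent of class at most two.

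As $H_1$ has finite index, it is the centralizer of a finite $H$-invariant set $E\subset A^e$. For almost all $i$, the set $T_i$ permutes $E_i$ by conjugation. So the centralizer $Z_i$ of $E_i$ in $\gen{T_i}$ has bounded index, and is generated by words of bounded length. The ultraproduct of these generating sets lies in $H_1$. Hence, for almost all $i$, the generators of $Z_i$ normalize $J_i$ and their triple commutators lie in $J_i$. So $Z_i/J_i$ is nilpotent of class at most two.

For $a,b\in Z_i$ we get $[a,b]^{k^2}\in[a^k,b^k]J_i$ for all $k$, whence $\tau([a,b])=0$. It follows from \eqref{eq:torsion} that $Z_i'$ is finite, of order at most $\nu_0$. So $Z_i$ is virtually abelian. Since $H_1\le Z^*$, the group $H_1'$ is finite too, which gives the last claim.
\end{proof}

\subsection{The dimension count}

\begin{thm}\label{thm:general}
For all $n$ and $\nu$ there is $N$ such that the following holds. If $\gen S$ acts $\nu$-properly on an $(n,\delta)$-thin injective space, then it is virtually abelian or contains an $N$-short free subgroup.
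\end{thm}
\begin{proof}
Otherwise we are in the setting of Section~\ref{sec:cubes}, with no $G_i$ virtually abelian. Call a subgroup of $\Gamma$ \emph{bad} if it is finitely generated and not virtually abelian. By Lemma~\ref{lem:extension}, bad subgroups exist, and the commutator subgroup of a bad subgroup contains a bad subgroup. Choose a bad $m$-thick subgroup $\Delta_0$ with $m\le n$ as large as possible.

Let $\Delta\le\Delta_0$ be bad, and put $L=L(\Delta)$. Then $L>0$, since $\Delta$ is infinite. Finite index subgroups of $\Delta$ are bad, so Proposition~\ref{prop:structure} applies. It gives $\ell_a([g,h])\le2C$, and hence $\ell_z([g,h])\le3C$, for all $g,h\in\Delta$. If $L=O(\delta)$, then $\nu$-properness shows that $\Delta$ has finitely many commutators, so it is virtually abelian. Hence $\delta=o(L)$.

By Lemmas~\ref{lem:tame} and~\ref{lem:hom}, each $\ell_a$ is at bounded distance from a homomorphism $\chi_a$. So $\ell_z$ is bounded on $\Delta'$. By Lemma~\ref{lem:average}, a finitely generated subgroup on which $\ell_z$ is bounded has scale $o(L)$. We conclude that
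\begin{equation}\label{eq:drop}
\text{finitely generated subgroups of $\Delta'$ have scale $o(L(\Delta))$, and some $\chi_a$ is nonzero.}
\end{equation}
In particular $m\ge1$.

Choose bad subgroups $\Lambda_1\le\Delta_0'$ and $\Lambda_2\le\Lambda_1'$. Let $T$ generate $\Delta_0$, and for $j=1,2$ put
\[ \Delta_j=\gen{s^{-1}\Lambda_js : s\in T}. \]
These groups are bad, $\Delta_1\le\Delta_0'$, and $\Delta_2\le\Delta_1'$. By \eqref{eq:drop}, their scales satisfy $L_1=o(L_0)$ and $L_2=o(L_1)$. Start with a frame adapted to $\Delta_0$, and use Corollary~\ref{cor:near} to adapt it first to $\Delta_1$ and then to $\Delta_2$. We get frames $(f^j_a)$ with centers $z_j$, such that $\|f^j_a-f^{j+1}_a\|$ and $d(z_j,z_{j+1})$ are $O(L_j)$.

Apply \eqref{eq:drop} to $\Delta_1$ and choose $a$ with $\chi_a\ne0$. By \eqref{eq:coord}, the function $\st(f^1_a/L_1)$ is unbounded on $\Delta_1z_1$. Since $f=f^2_a$ is within $O(L_1)$ of $f^1_a$, there is $g\in\Delta_1$ with
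\begin{equation}\label{eq:translate}
|(gf-f)(z_1)|\ge L_1.
\end{equation}

Suppose that for every $s\in T$, any two values of $sf-f$ on the orbit $\Delta_0z_1$ differ by $o(L_1)$. The same then holds for every $\gamma\in\Delta_0$. So $\gamma\mapsto(\gamma f-f)(z_1)$ is a homomorphism from $\Delta_0$ to the abelian group $\R^*/o(L_1)$. This contradicts \eqref{eq:translate}, because $g\in\Delta_0'$.

Hence there are $s\in T$, points $y,y'\in\Delta_0z_1$ and a real $c>0$ with
\[ (sf-f)(y)-(sf-f)(y')\ge cL_1. \]
The points $y,y'$ are within $O(L_0)=o(K)$ of $z_2$, and $\|sf-f\|=o(K)$. So Lemma~\ref{lem:split} applies to $sf$ and $f$. Since $\Lambda_2$ and $s^{-1}\Lambda_2s$ lie in $\Delta_2$, the generators of $\Lambda_2$ move $sf$, $z_2$ and every $f^2_b$ by $O(L_2)=o(L_1)$. Also $\delta=o(L_1)$. Therefore the bad group $\Lambda_2$ is $(m+1)$-thick, contrary to the choice of $m$.
\end{proof}

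\section{Helly groups and other applications}\label{sec:app}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $Go$ be a $D$-dense orbit, with $D>0$, and put $\delta=3D$. The vertices of an $m$-dimensional $\ell^\infty$-cube of side $3D$ give $2^m$ distinct orbit points at mutual distance at most $5D$. By properness $m$ is bounded, so the space is $(n,\delta)$-thin for some $n$. The action is $\nu$-proper with $\nu(R)=|\{g:d(o,go)\le R\delta+2D\}|$. Apply Theorem~\ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The space is $(n,0)$-thin and the action is $\nu$-proper with $\nu\equiv b$. Apply Theorem~\ref{thm:general}.
\end{proof}

\subsection{Helly groups and hierarchically hyperbolic groups}
A \emph{Helly graph} is a connected graph in which pairwise intersecting balls always have a common vertex. A \emph{Helly group} is a group acting geometrically on such a graph.

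\begin{proof}[Proof of Corollary~\ref{cor:main}]
Helly groups act geometrically on injective spaces \cite{CCGHO}. Weak Garside groups of finite type and Artin groups of FC-type are Helly \cite{HuO}. Hierarchically hyperbolic groups act properly and coboundedly on injective spaces \cite{HHP}. So Theorem~\ref{thmA} gives a free pair $a,b\in S^N$, and $w(H,S)^N\ge3$. A finite set $A$ spans a forest in the Cayley graph on $a,b$. So $|gA\setminus A|\ge|A|/2$ for $g=a$ or $g=b$, and one of the $N$ letters of $g$ satisfies the stated inequality.
\end{proof}

\subsection{Necessity of the hypotheses}
In both examples below, all short pairs satisfy the nontrivial relation $[[x,y],[x^{-1},y]]=1$. Osin used the same mechanism for Baumslag--Solitar groups \cite{Osi}.

\begin{ex}\label{ex:tree}
The group $\gen{a,t\mid a^2,\ [a,t^jat^{-j}]\text{ for }1\le j\le k}$ is a non-ascending HNN extension of $(\Z/2)^{k+1}$. It acts on a tree with finite stabilizers and is not virtually abelian. A commutator of two words of length at most $N$ is a product of elements $t^jat^{-j}$ with $|j|\le4N$. These commute when $k\ge8N$. So the constant in Theorem~\ref{thmB} must depend on $b$.
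\end{ex}

\begin{ex}\label{ex:LM}
Leary and Minasyan \cite{LM} showed that
\[ \gen{a,b,t\mid[a,b],\ ta^2b^{-1}t^{-1}=a^2b,\ tab^2t^{-1}=a^{-1}b^2} \]
is a CAT(0) group. It acts on the Euclidean plane, with $a$ and $b$ as translations and $t$ as a rotation of infinite order. So for $c=a^{5^k}$, the subgroup $\gen{c,t}$ is not virtually abelian. The conjugates $t^jct^{-j}$ with $|j|\le k$ lie in $\gen{a,b}$. Hence $\gen{c,t}$ contains no $N$-short free subgroup once $k\ge4N$.
\end{ex}

\begin{thebibliography}{CCGHO}

\bibitem[ANS]{ANS} C.~Abbott, T.~Ng and D.~Spriano, Hierarchically hyperbolic groups and uniform exponential growth, \emph{Math. Z.} 306 (2024).

\bibitem[Boc]{Boc} J.~Bochi, Inequalities for numerical invariants of sets of matrices, \emph{Linear Algebra Appl.} 368 (2003).

\bibitem[BF]{BF} E.~Breuillard and K.~Fujiwara, On the joint spectral radius for isometries of non-positively curved spaces and uniform growth, \emph{Ann. Inst. Fourier} 71 (2021).

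\bibitem[BG]{BG} E.~Breuillard and T.~Gelander, Uniform independence in linear groups, \emph{Invent. Math.} 173 (2008).

\bibitem[CS]{CS} P.-E.~Caprace and M.~Sageev, Rank rigidity for CAT(0) cube complexes, \emph{Geom. Funct. Anal.} 21 (2011).

\bibitem[CCGHO]{CCGHO} J.~Chalopin, V.~Chepoi, A.~Genevois, H.~Hirai and D.~Osajda, Helly groups, \emph{Geom. Topol.} 29 (2025).

\bibitem[Dre]{Dre} A.~Dress, Trees, tight extensions of metric spaces, and the cohomological dimension of certain groups, \emph{Adv. Math.} 53 (1984).

\bibitem[DHS]{DHS} M.~Durham, M.~Hagen and A.~Sisto, Boundaries and automorphisms of hierarchically hyperbolic spaces, \emph{Geom. Topol.} 21 (2017); correction, 24 (2020).

\bibitem[Fur]{Fur} H.~Furstenberg, Noncommuting random products, \emph{Trans. Amer. Math. Soc.} 108 (1963).

\bibitem[GSh]{GSh} S.~Gersten and H.~Short, Rational subgroups of biautomatic groups, \emph{Ann. of Math.} 134 (1991).

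\bibitem[GM]{GM} I.~Goldsheid and G.~Margulis, Lyapunov indices of a product of random matrices, \emph{Russian Math. Surveys} 44 (1989).

\bibitem[GSc]{GSc} M.~Goldstein and W.~Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, \emph{Ann. of Math.} 154 (2001).

\bibitem[Gro]{Gro} A.~Grothendieck, Crit\`eres de compacit\'e dans les espaces fonctionnels g\'en\'eraux, \emph{Amer. J. Math.} 74 (1952).

\bibitem[GJN]{GJN} R.~Gupta, K.~Jankiewicz and T.~Ng, Groups acting on CAT(0) cube complexes with uniform exponential growth, arXiv:2006.03547.

\bibitem[HHP]{HHP} T.~Haettel, N.~Hoda and H.~Petyt, Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity, \emph{Geom. Topol.} 27 (2023).

\bibitem[HO]{HO} T.~Haettel and D.~Osajda, Locally elliptic actions, torsion groups, and nonpositively curved spaces, arXiv:2110.12431.

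\bibitem[HuO]{HuO} J.~Huang and D.~Osajda, Helly meets Garside and Artin, \emph{Invent. Math.} 225 (2021).

\bibitem[JL]{JL} M.~J{\o}rgensen and U.~Lang, A combinatorial higher-rank hyperbolicity condition, preprint, 2022.

\bibitem[KS]{KS} A.~Kar and M.~Sageev, Uniform exponential growth for CAT(0) square complexes, \emph{Algebr. Geom. Topol.} 19 (2019).

\bibitem[Kou]{Kou} M.~Koubi, Croissance uniforme dans les groupes hyperboliques, \emph{Ann. Inst. Fourier} 48 (1998).

\bibitem[Lan]{Lan} U.~Lang, Injective hulls of certain discrete metric spaces and groups, \emph{J. Topol. Anal.} 5 (2013).

\bibitem[LM]{LM} I.~Leary and A.~Minasyan, Commensurating HNN extensions: nonpositive curvature and biautomaticity, \emph{Geom. Topol.} 25 (2021).

\bibitem[Man]{Man} J.~Mangahas, Uniform uniform exponential growth of subgroups of the mapping class group, \emph{Geom. Funct. Anal.} 19 (2010).

\bibitem[Neu]{Neu} B.~H.~Neumann, Groups covered by permutable subsets, \emph{J. London Math. Soc.} 29 (1954).

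\bibitem[Osi]{Osi} D.~Osin, Weakly amenable groups, \emph{Contemp. Math.} 298 (2002).

\bibitem[RN]{RN} C.~Ryll-Nardzewski, On fixed points of semigroups of endomorphisms of linear spaces, \emph{Proc. Fifth Berkeley Sympos. Math. Statist. and Probability}, vol.~II, 1967.

\bibitem[SW]{SW} M.~Sageev and D.~Wise, The Tits alternative for CAT(0) cubical complexes, \emph{Bull. London Math. Soc.} 37 (2005).

\bibitem[SS]{SS} R.~Sauer and E.~Schesler, Non-uniform exponential growth and the decay of growth rates in growing dimensions, arXiv:2605.30163.

\bibitem[Sch]{Sch} J.~Schillewaert, A local-to-global fixed point theorem for CAT(0) spaces with a uniform elliptic gap, arXiv:2610.41468.

\bibitem[WY]{WY} R.~Wan and W.~Yang, Uniform exponential growth in groups with proper product actions on hyperbolic spaces, preprint, 2023.

\end{thebibliography}

\end{document}
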